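# The Erdős–Szekeres exponent in higher dimensions: points, hyperplanes and flats

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every set of $2^{C_d n^{1/(d-1)}\log^5 n}$ points in general position in $\mathbb R^d$ contains $n$ points in convex position. This matches the lower bound of Károlyi and Valtr, and proves Füredi's conjecture, up to the factor $\log^5 n$ in the exponent. For $d\ge3$ the best previous bound was the $2^{o(n)}$ of Pohoata and Zakharov. We also sharpen the Erdős–Szekeres theorem for $k$-flats of Bárány, Kalai and Pór. In particular, for hyperplanes we replace their bound $\binom{2n-4}{n-2}$ by $2^{n^{1/(d-1)+o(1)}}$, and the exponent $1/(d-1)$ is optimal.

## 1. Introduction

Logarithms are to base 2. The letters $c,C$ denote positive constants that depend only on $d$ and may change from line to line. Implied constants also depend only on $d$.

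### 1.1. Points

A set in $\mathbb R^d$ is in *general position* if any $d+1$ or fewer of its points are affinely independent. Let $ES_d(n)$ be the least $N$ such that every set of at least $N$ points in general position in $\mathbb R^d$ contains $n$ points in convex position.

Erdős and Szekeres [8, 9] proved $2^{n-2}<ES_2(n)\le\binom{2n-4}{n-2}+1$. Suk [20] showed that $ES_2(n)=2^{n+o(n)}$. The error term was improved in [11], and recently to $O(n^{1/3})$ by Hu, Shao and Shen [12].

In higher dimensions, Károlyi and Valtr [13] proved
$$ES_d(n)\ge 2^{cn^{1/(d-1)}},$$
and Füredi conjectured that this is the right order of the exponent (see [2, 13]). The best known upper bound for $d\ge3$ is $ES_d(n)=2^{o(n)}$, due to Pohoata and Zakharov [17]. Their exponent is $O(n/\log_{(5)}n)$, with a five times iterated logarithm. They remark that the number of iterations can be reduced somewhat; see also [7]. To my knowledge, no bound of the form $2^{n^{1-\varepsilon}}$ was known in any fixed dimension.

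**Theorem 1.** *For every $d\ge2$ and all sufficiently large $n$,*
$$ES_d(n)\le 2^{Cn^{1/(d-1)}(\log n)^5}.$$
*Consequently $\log ES_d(n)=n^{1/(d-1)+o(1)}$.*

Füredi's conjecture in its exact form asks for the removal of the factor $(\log n)^5$. We do not prove that.

### 1.2. Flats

Following Bárány, Kalai and Pór [2], distinct $k$-flats $U_1,\dots,U_n\subset\mathbb R^d$ are in *convex position* if there is a $d$-polytope $P$ such that each $U_i\cap P$ is a $k$-face of $P$. They use the following notions of general position.

* Hyperplanes are in general position if any $d$ meet in exactly one point and no $d+1$ have a common point.
* For $k\le d-2$, they require a $(d-k)$-flat $E$ that meets each flat in one point, such that these points span $E$ and no three of them are collinear.

Let $N(k,d,n)$ be the least $N$ such that every such family of at least $N$ flats contains $n$ in convex position. The main theorem of [2] says that this number is finite. Its proof gives
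$$N(k,d,n)\le 2^{n+o(n)}\quad(k\le d-2),\qquad N(d-1,d,n)\le\binom{2n-4}{n-2},$$
the second bound by reduction to the planar result of [3].

For $k\le d-2$ this hypothesis admits essentially planar examples, and the first bound is then optimal (Theorem 2(b)). We therefore also consider the following conditions.

* **(S)** Some $(d-k)$-flat $E$ meets each flat in one point, and these points are distinct and in general position in $E$.
* **(P)** Some affine surjection $\mathbb R^d\to\mathbb R^{k+1}$ maps the flats to distinct hyperplanes in general position.

A family is *generic* if it satisfies both, as almost every finite family does. Define $N_{\rm S}(k,d,n)$ and $N_{\rm gen}(k,d,n)$ like $N(k,d,n)$, for families satisfying (S) and for generic families respectively.

**Theorem 2.** *Fix $d\ge2$ and $0\le k\le d-1$, and let $n$ be sufficiently large.*

**(a)** *For hyperplanes, under exactly the hypothesis of [2],*
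$$cn^{1/(d-1)}\le\log N(d-1,d,n)\le Cn^{1/(d-1)}(\log n)^5.$$

**(b)** *If $k\le d-2$, then $N(k,d,n)>2^{n-(d-k)}$, whereas $N_{\rm S}(k,d,n)=ES_{d-k}(n)$. Hence*
$$cn^{1/(d-k-1)}\le\log N_{\rm S}(k,d,n)\le Cn^{1/(d-k-1)}(\log n)^5.$$

**(c)** *With $\gamma=\max(k,d-1-k)$,*
$$cn^{1/(d-1)}\le\log N_{\rm gen}(k,d,n)\le Cn^{1/\gamma}(\log n)^5.$$

**(d)** *For lines in $\mathbb R^3$, $N_{\rm gen}(1,3,n)=2^{\Theta(n)}$.*

Thus for $d\ge3$, any $2^{n^{1/2+o(1)}}$ generic $k$-flats contain $n$ in convex position, with exactly one exception: lines in $\mathbb R^3$.

### 1.3. Outline

Consider the points $\sum_j z_j\varepsilon^jv_j$, $z\in\{0,1\}^\ell$, where the $v_j$ are generic and $\varepsilon$ is tiny. Each of the $\Theta(\ell^{d-1})$ cells of the arrangement of hyperplanes $v_j^\perp$ gives a vertex of their convex hull. We show that every large point set contains a subset that behaves enough like this example.

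First we place some of the points at the leaves of a binary tree of depth $L$, so that each leaf sees each of its $L$ sibling subtrees in essentially one direction (Lemma 3). These directions depend on the leaf. To compare different leaves, we give each leaf a family of linear functionals. The family approximates all functionals, yet has few possible combinatorial types (Lemma 4). We then find a subtree on which the signs of these functionals depend only on the level and the branch taken (Lemma 5). Either this subtree immediately gives a large set in convex position, or each functional behaves as in the example at all but $O(\log L)$ levels. A packing estimate (Lemma 6) and a random choice of levels finish the proof.

## 2. Notation and tools

Put $D=d-1$. A sequence $V=(v_1,\dots,v_L)$ in $\mathbb R^d$, with $L\ge d$, is *uniform* if any $d$ of its terms are linearly independent. A *normal* of $V$ is a nonzero vector orthogonal to $D$ of its terms. Define the pseudometric
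$$\rho_V(u,u')=\#\{i:\operatorname{sgn}\langle u,v_i\rangle\ne\operatorname{sgn}\langle u',v_i\rangle\},$$
where signs lie in $\{-,0,+\}$.

We use four standard results.

**(T1) Simplicial partitions** (Matoušek [14]). Let $X\subset\mathbb R^d$ be finite and let $2\le s<|X|$. Then $X$ can be partitioned into classes with sizes in $[s,2s)$, each enclosed in a relatively open simplex, so that every hyperplane crosses $O((|X|/s)^{1-1/d})$ of the simplices. Here "crosses" means "meets but does not contain".

Suppose that $X$ is in general position and $|X|\ge2(d+1)K$. Take $s=\lfloor |X|/(2K)\rfloor\ge d+1$, so that no class lies in a hyperplane. Keeping $K$ classes, we obtain *$K$ disjoint subsets of $X$, each of size at least $|X|/(4K)$, such that every hyperplane meets $O(K^{1-1/d})$ of their convex hulls.*

**(T2) Sign patterns** (Warren, Pollack–Roy; see [15, Theorem 6.2.1]). If $M\ge\nu\ge2$, then $M$ real polynomials of degree at most $\Delta$ in $\nu$ variables have at most $(50\Delta M/\nu)^\nu$ sign patterns.

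**(T3) Same-type lemma** (Bárány and Valtr [4]). Let $Y_1,\dots,Y_{D+1}\subset\mathbb R^D$ be disjoint finite sets whose union is in general position. Then there are $Z_j\subset Y_j$ with $|Z_j|\ge c|Y_j|$ such that all tuples in $Z_1\times\dots\times Z_{D+1}$ have the same orientation.

**(T4) The chirotope determines the covectors** [5, Chapter 3]. If $(w_a)_{a\in A}$ is a finite spanning family in $\mathbb R^d$, then the signs of all determinants $\det(w_{a_1},\dots,w_{a_d})$ determine the set
$$\{(\operatorname{sgn}\langle w_a,v\rangle)_{a\in A}:v\in\mathbb R^d\}.$$

## 3. Four lemmas

Throughout, $L$ is sufficiently large in terms of $d$.

### 3.1. A binary tree of points

We choose random parts of a simplicial partition, an idea used for the same-type lemma by Rubin [18]; see also [6].

**Lemma 3.** *Let $X\subset\mathbb R^d$ be a finite set in general position with $|X|\ge2^{CL\log L}$. Then there are a set $G\subset\{0,1\}^L$ with $|G|\ge2^{L-1}$, distinct points $p_x\in X$, and uniform sequences $V(x)=(v_1(x),\dots,v_L(x))$ for $x\in G$, with the following property. If $x,y\in G$ first differ at coordinate $i$, and $w$ is a normal of $V(x)$ with $\langle w,v_i(x)\rangle\ne0$, then*
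$$\operatorname{sgn}\langle w,p_y-p_x\rangle=\operatorname{sgn}\langle w,v_i(x)\rangle.$$

*Proof.* Let $K=L^{d(d+1)}$, and take $C$ so large that $|X|\ge(d+1)(4K)^L$. Applying (T1) recursively gives a complete $K$-ary tree of depth $L$ whose nodes are nonempty subsets of $X$, called clusters. The children of a cluster are disjoint subsets of it, and every hyperplane meets $O(K^{1-1/d})$ of their convex hulls. Fix a representative point in each cluster.

Choose a random binary subtree as follows. Starting at the root, at each selected non-leaf cluster independently choose a uniformly random ordered pair of distinct children. Denote the selected clusters by $X_s$, where $s$ is a binary string of length at most $L$.

For $x\in\{0,1\}^L$, let $p_x$ be the representative of $X_x$. Let
$$Y_i(x)=X_{x_1\dots x_{i-1}(1-x_i)}$$
be the sibling cluster at level $i$, let $q_i(x)$ be its representative, and put $v_i(x)=q_i(x)-p_x$. The clusters $X_x,Y_1(x),\dots,Y_L(x)$ are disjoint, so $V(x)$ is uniform by general position.

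For a $D$-set $I\subset[L]$, let $H_I(x)$ be the hyperplane through $p_x$ and the points $q_j(x)$, $j\in I$. Call $x$ *good* if $H_I(x)\cap\operatorname{conv}Y_i(x)=\emptyset$ for all such $I$ and all $i\notin I$.

Fix $x$, $I$ and $i\notin I$. Condition on the path of clusters leading to $X_x$ and on the siblings at all levels other than $i$. This determines $H_I(x)$, while $Y_i(x)$ is uniformly distributed among $K-1$ children of a fixed cluster. So $H_I(x)$ meets $\operatorname{conv}Y_i(x)$ with probability $O(K^{-1/d})=O(L^{-d-1})$. There are at most $L^d$ pairs $(I,i)$, so $x$ is good with probability at least $1/2$. Fix an outcome in which the set $G$ of good strings has size at least $2^{L-1}$.

Now let $x,y,i,w$ be as in the statement. Then $p_x+w^\perp=H_I(x)$ for some $I$ not containing $i$. Both $p_y$ and $q_i(x)$ belong to $Y_i(x)$, which lies strictly on one side of this hyperplane. ∎

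### 3.2. Approximating all functionals with few types

Part (i) of the next lemma is an $\varepsilon$-net argument in the style of [10].

**Lemma 4.** *There is a finite index set $A$, depending only on $L$ and $d$, with the following property. To every uniform sequence $V=(v_1,\dots,v_L)$ one can assign normals $w_a(V)$, $a\in A$, and a set $\Lambda(V)\subset\{-,0,+\}^A$, so that:*

*(i) for every $u\ne0$ there is $a\in A$ with $\rho_V(u,w_a(V))\le C\log^2L$;*

*(ii) $|\Lambda(V)|\le L^C$, and $(\operatorname{sgn}\langle w_a(V),v_i\rangle)_{a\in A}\in\Lambda(V)$ for every $i$;*

*(iii) as $V$ varies, $\Lambda(V)$ takes at most $2^{L/4}$ values.*

*Proof.* Let $r=\lfloor\varepsilon L/\log L\rfloor$, where the small constant $\varepsilon=\varepsilon(d)>0$ is chosen at the end. For $u,u'\in\mathbb R^d$ put
$$S(u,u')=\{i:\langle u,v_i\rangle\langle u',v_i\rangle<0\}.$$
By (T2) there are $O(L^{2d})$ such sets. Let $t_0=3d(L/r)\ln L=O(\log^2L)$. A random $r$-subset of $[L]$ misses a given set of size at least $t_0$ with probability at most $e^{-t_0r/L}=L^{-3d}$. So we can fix $R=\{i_1<\dots<i_r\}$, depending on $V$, that meets every $S(u,u')$ of size at least $t_0$.

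Let $A=\{\pm1\}\times\binom{[r]}D$, so that $|A|\le2L^D$. For $a=(\sigma,\{j_1<\dots<j_D\})$, define $w_a=w_a(V)$ by
$$\langle w_a,v\rangle=\sigma\det(v_{i_{j_1}},\dots,v_{i_{j_D}},v)\qquad(v\in\mathbb R^d).$$
These are normals of $V$. They span $\mathbb R^d$, because they include nonzero multiples of the basis dual to $v_{i_1},\dots,v_{i_d}$. Put
$$\Lambda(V)=\{(\operatorname{sgn}\langle w_a,v\rangle)_{a\in A}:v\in\mathbb R^d\}.$$
By (T2), $|\Lambda(V)|=O(|A|^d)$, which proves (ii).

For (i), choose $\sigma_i\in\{\pm1\}$ with $\sigma_i\langle u,v_i\rangle\ge0$ for $i\in R$. The cone
$$\{w:\sigma_i\langle w,v_i\rangle\ge0\text{ for all }i\in R\}$$
contains $u\neq 0$ and contains no line, so it has an extreme ray. This ray is orthogonal to $D$ of the $v_i$ with $i\in R$, so it is generated by some $w_a$. Then $S(u,w_a)\cap R=\emptyset$, and hence $|S(u,w_a)|<t_0$. Each of $u$ and $w_a$ is orthogonal to at most $D$ terms of $V$. Therefore $\rho_V(u,w_a)\le t_0+2D$.

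For (iii), by (T4) it suffices to count the sign patterns of the $|A|^d$ determinants $\det(w_{a_1},\dots,w_{a_d})$. These are fixed polynomials of degree at most $d^2$ in the $dr$ coordinates of $v_{i_1},\dots,v_{i_r}$. By (T2) they have at most $2^{C_0r\log L}$ sign patterns, where $C_0$ depends on $d$ but not on $\varepsilon$. Take $\varepsilon\le1/(4C_0)$. ∎

### 3.3. A subtree with homogeneous colours

The second half of the next proof adapts the signature counting of Pach, Solymosi and Tardos [16].

**Lemma 5.** *Let $G\subset\{0,1\}^L$ be nonempty, let $\Lambda$ be a set of $Q$ colours, and let $\lambda_1,\dots,\lambda_L:G\to\Lambda$ be arbitrary maps. Put $h=\lfloor\log|G|/\log(2LQ)\rfloor$. Then for some*
$$\ell\ge h/\log(LQ^2+1)$$
*there are levels $i_1<\dots<i_\ell$, colours $\alpha_j^0,\alpha_j^1\in\Lambda$ for $j\in[\ell]$, and a map $\psi:\{0,1\}^\ell\to G$, such that:*

*(i) if $z,z'$ first differ at $j$, then $\psi(z),\psi(z')$ first differ at $i_j$;*

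*(ii) $\lambda_{i_j}(\psi(z))=\alpha_j^{z_j}$ for all $z$ and $j$.*

*Proof.* We first show how to split a set $F\subset G$ with $|F|\ge2$. Walk from the root of the binary tree to a leaf, always moving to a child whose subtree contains at least as many elements of $F$ as that of its sibling. The $L$ rejected subtrees together contain $|F|-1\ge|F|/2$ elements of $F$. So at some level $i$, both subtrees contain at least $|F|/(2L)$ elements. In each of these two, keep a largest colour class of $\lambda_i$.

This gives sets $F_0,F_1\subset F$ of size at least $|F|/(2LQ)$ and a *letter* $(i,\alpha^0,\alpha^1)$. All strings of $F_0\cup F_1$ agree before coordinate $i$, and every $x\in F_b$ has $x_i=b$ and $\lambda_i(x)=\alpha^b$.

Starting from $F_\emptyset=G$, split recursively to depth $h$. The definition of $h$ makes this possible. We obtain nonempty sets $F_s$ for binary strings $s$ with $|s|\le h$, and letters $\kappa_s$ for $|s|<h$. The levels of the letters strictly increase along each branch.

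Define sets of words $W_s$ as follows. If $|s|=h$, then $W_s$ consists of the empty word. Otherwise,
$$W_s=W_{s0}\cup W_{s1}\cup\{\kappa_s\omega:\omega\in W_{s0}\cap W_{s1}\}.$$
By induction, each word $(i_1,\alpha_1^0,\alpha_1^1)\cdots(i_\ell,\alpha_\ell^0,\alpha_\ell^1)$ in $W_s$ has increasing levels and admits a map $\psi$ into $F_s$ satisfying (i) and (ii). Indeed, for $\kappa_s\omega$ we combine the maps for $\omega$ into $F_{s0}$ and $F_{s1}$.

The letter $\kappa_s$ occurs in no word of $W_{s0}\cup W_{s1}$. Hence $|W_s|=|W_{s0}|+|W_{s1}|$, and so $|W_\emptyset|=2^h$. There are at most $LQ^2$ letters. If $\ell$ is the greatest length of a word in $W_\emptyset$, it follows that $2^h\le(LQ^2+1)^\ell$. ∎

### 3.4. Many well-separated functionals

The next lemma supplies the exponent $d-1$. It uses cuts of well-separated sets in prescribed proportions, as in [1, 19]. We include the short proof that such cuts exist.

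**Lemma 6.** *Let $V$ be a uniform sequence of length $\ell\ge d$, and let $s\ge1$ be an integer. Then there are at least $(c\ell/s)^D$ nonzero vectors with pairwise $\rho_V$-distance at least $s$.*

*Proof.* Multiplying terms of $V$ by nonzero scalars does not change $\rho_V$. So we may assume that they lie in an affine hyperplane missing the origin, where they are in general position. Split them into $d$ nearly equal parts and apply (T3). We obtain disjoint sets $Z_1,\dots,Z_d$ of a common size $g\ge c\ell$, such that $\det(z_1,\dots,z_d)$ has the same nonzero sign for all choices $z_j\in Z_j$. By multilinearity the same holds for $z_j\in\operatorname{conv}Z_j$. In particular:

$(*)$ No nonzero vector is orthogonal to a point of each of the sets $\operatorname{conv}Z_1,\dots,\operatorname{conv}Z_d$.

Fix $\mathbf k=(k_1,\dots,k_D)\in[g]^D$, and put $k_d=1$. Let $F_j(u)$ be the $k_j$-th smallest of the numbers $\langle u,z\rangle$, $z\in Z_j$, counted with multiplicity. The map $F=(F_1,\dots,F_d)$ is continuous. Fix $z_j\in Z_j$, and let $T$ be the invertible linear map $T(u)=(\langle u,z_j\rangle)_{j\le d}$.

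For $0\le\tau\le1$, the $j$-th coordinate of $(1-\tau)F(u)+\tau T(u)$ is the inner product of $u$ with a point of $\operatorname{conv}Z_j$. By $(*)$, this homotopy never vanishes on the unit sphere. Hence $F/\|F\|:S^{d-1}\to S^{d-1}$ has degree $\pm1$ and is onto. So there is a unit vector $u_{\mathbf k}$ with
$$F_1(u_{\mathbf k})=\dots=F_D(u_{\mathbf k})=0.$$

The vector $u_{\mathbf k}$ is orthogonal to at most $D$ terms of $V$, and therefore to exactly one in each of $Z_1,\dots,Z_D$. Thus, for $j\le D$, it has negative inner product with exactly $k_j-1$ elements of $Z_j$. It follows that
$$\rho_V(u_{\mathbf k},u_{\mathbf k'})\ge\max_j|k_j-k_j'|.$$
Now take those $\mathbf k$ with all $k_j\equiv1\pmod s$. There are at least $(g/s)^D$ of them. ∎

## 4. Proof of Theorem 1

Let $X$ satisfy the hypothesis of Lemma 3. We show that $X$ contains at least
$$c\,(L/\log^4L)^D\tag{1}$$
points in convex position. The theorem follows on taking $L=\lceil C'n^{1/D}\log^4n\rceil$ with $C'$ large, since then $L\log L=O(n^{1/D}\log^5n)$.

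We may assume that $X$ has no $L^D$ points in convex position. Recall that a finite set is in convex position if each of its points is the unique minimizer, over the set, of some linear functional.

**Step 1: a homogeneous cube.** Take $G$, $p_x$ and $V(x)$ from Lemma 3, and apply Lemma 4 to each $V(x)$. By Lemma 4(iii), there is $G'\subset G$ with $|G'|\ge2^{L/2}$ on which $\Lambda(V(x))$ is a fixed set $\Lambda$. By Lemma 4(ii), $|\Lambda|\le L^C$, and
$$\lambda_i(x)=\big(\operatorname{sgn}\langle w_a(V(x)),v_i(x)\rangle\big)_{a\in A}$$
defines maps $\lambda_i:G'\to\Lambda$. Lemma 5 gives levels $i_j$, sign vectors $\alpha_j^0,\alpha_j^1\in\{-,0,+\}^A$, and a map $\psi:\{0,1\}^\ell\to G'$, where
$$\ell\ge cL/\log^2L.$$

For $z\in\{0,1\}^\ell$ write
$$p^z=p_{\psi(z)},\qquad w_a^z=w_a(V(\psi(z))),\qquad v_j^z=v_{i_j}(\psi(z)).$$
The points $p^z$ are distinct, and Lemma 5(ii) says that
$$\operatorname{sgn}\langle w_a^z,v_j^z\rangle=\alpha_j^{z_j}(a).\tag{2}$$
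By Lemma 5(i) and Lemma 3, if $z,z'$ first differ at $j$ and $\alpha_j^{z_j}(a)\ne0$, then
$$\operatorname{sgn}\langle w_a^z,p^{z'}-p^z\rangle=\alpha_j^{z_j}(a).\tag{3}$$

**Step 2: few coordinates are irregular.** Call $j\in[\ell]$ *regular for $a$* if $\{\alpha_j^0(a),\alpha_j^1(a)\}=\{+,-\}$. We claim that each $a\in A$ has at most
$$f:=2D+2D\log L$$
irregular coordinates.

Apply (2) with $z$ the all-zero string. By uniformity, $\alpha_j^0(a)=0$ for at most $D$ values of $j$. The all-one string gives the same bound for $\alpha_j^1(a)$.

Let $J_+$ be the set of $j$ with $\alpha_j^0(a)=\alpha_j^1(a)=+$. Consider the $2^{|J_+|}$ points $p^z$ with $z$ supported on $J_+$. By (3), each such $p^z$ is the unique minimizer of $\langle w_a^z,\cdot\rangle$ among them. So these points are in convex position, and $|J_+|\le D\log L$. The coordinates with two minus signs are bounded in the same way, using $-w_a^z$. This proves the claim.

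**Step 3: many different sign sequences.** Let $t=O(\log^2L)$ be an integer upper bound for the distance in Lemma 4(i), and put
$$s=2t+\lceil4f\ln(4L^D)\rceil=O(\log^2L).$$
Let $\mathbf 0$ be the all-zero string. Apply Lemma 6 to $V'=(v_1^{\mathbf 0},\dots,v_\ell^{\mathbf 0})$. After discarding any surplus, we have $m$ nonzero vectors with pairwise $\rho_{V'}$-distance at least $s$, where
$$c\,(L/\log^4L)^D\le m\le L^D.$$

The sequence $V'$ is a subsequence of $V(\psi(\mathbf 0))$. By Lemma 4(i), each of our $m$ vectors is therefore within $\rho_{V'}$-distance $t$ of some $w_a^{\mathbf 0}$. By the triangle inequality and (2), we obtain a set $B\subset A$ of size $m$ such that
$$\#\{j:\alpha_j^0(a)\ne\alpha_j^0(a')\}\ge4f\ln(4L^D)\qquad\text{for distinct }a,a'\in B.\tag{4}$$

**Step 4: sampling the coordinates.** Form $J\subset[\ell]$ by including each coordinate independently with probability $1/(4f)$. Say that $a\in B$ *survives* if both of the following hold:

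* every $j\in J$ is regular for $a$;
* for every $a'\in B\setminus\{a\}$, some $j\in J$ has $\alpha_j^0(a)\ne\alpha_j^0(a')$.

By Step 2, the first condition fails with probability at most $1/4$. By (4), the second fails with probability at most $m/(4L^D)\le1/4$. Fix a set $J$ for which there are at least $m/2$ survivors.

For a survivor $a$, define $z(a)\in\{0,1\}^\ell$ as follows. If $j\notin J$, put $z(a)_j=0$. If $j\in J$, let $z(a)_j$ be the unique bit $b$ with $\alpha_j^b(a)=+$.

Let $a,a'$ be distinct survivors. For some $j\in J$ the signs $\alpha_j^0(a)$ and $\alpha_j^0(a')$ are nonzero and different, so $z(a)\ne z(a')$. The first coordinate at which these strings differ lies in $J$. By (3) and the definition of $z(a)$,
$$\big\langle w_a^{z(a)},\,p^{z(a')}-p^{z(a)}\big\rangle>0.$$
Hence the points $p^{z(a)}$, with $a$ ranging over the survivors, are distinct and in convex position. There are at least $m/2$ of them. This proves (1) and Theorem 1. ∎

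## 5. Proof of Theorem 2

We use the following variant of [2, Lemma 2.1].

**Lemma 7.** *Distinct $k$-flats $U_1,\dots,U_n$, $n\ge2$, are in convex position if and only if there are points $p_i\in U_i$ and affine functions $h_i$ vanishing on $U_i$ such that $h_i(p_j)>0$ for all $i\ne j$.*

*Proof.* Given the polytope $P$, take $p_i$ in the relative interior of the face $U_i\cap P$. Take $h_i$ nonnegative on $P$ and vanishing, within $P$, exactly on that face. These faces are distinct and have the same dimension, so $h_i(p_j)>0$ for $i\ne j$.

Conversely, let $p_0$ be the average of the $p_i$, so that $h_i(p_0)>0$ for all $i$. Take a tiny $d$-simplex around $p_0$ and a tiny $k$-simplex $P_i\subset U_i$ around each $p_i$. The convex hull $P$ of all these simplices satisfies $h_i\ge0$ on $P$ and $P\cap\{h_i=0\}=P_i=P\cap U_i$. ∎

### 5.1. Sections, and part (b)

Suppose that (S) holds, with $U_i\cap E=\{p_i\}$. The directions of $U_i$ and $E$ are complementary. So every affine function on $E$ vanishing at $p_i$ extends to one on $\mathbb R^d$ vanishing on $U_i$. By Lemma 7, if some of the $p_i$ are in convex position, then so are the corresponding flats. Thus
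$$N_{\rm S}(k,d,n)\le ES_{d-k}(n).\tag{5}$$

Put $e=d-k\ge2$. By Lemma 7, parallel flats $\{p_i\}\times\mathbb R^k$, with $p_i\in\mathbb R^e$, are in convex position exactly when the $p_i$ are. So equality holds in (5). The bounds on $N_{\rm S}$ now follow from Theorem 1 and [13].

By [9], there are $2^{n-e}$ points in a plane of $\mathbb R^e$ with no three collinear and no $n-e+2$ in convex position. Add $e-2$ points so that the set affinely spans $\mathbb R^e$. There are still no three collinear points, and a subset in convex position has at most $(n-e+1)+(e-2)=n-1$ points. The corresponding parallel flats show that $N(k,d,n)>2^{n-e}$. This proves (b).

### 5.2. Projections, and the remaining upper bounds

Let $k\ge1$. We claim that any family of at least $ES_{k+1}(2n-1)$ flats satisfying (P) contains $n$ in convex position.

Let $\pi$ be the surjection in (P). After a translation we can write
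$$\pi(U_i)=\{x\in\mathbb R^{k+1}:1+\langle a_i,x\rangle=0\},\qquad a_i\ne0.$$
Suppose a nonzero vector $(s,u)$ were orthogonal to $k+2$ of the vectors $(1,a_i)$. Then the corresponding hyperplanes would have a common point (if $s\ne0$) or a common direction (if $s=0$). Both are excluded, so the points $a_i$ are in general position.

Select $2n-1$ of the $a_i$ in convex position. For each selected $a_j$, choose $u_j$ such that $a_j$ is the unique minimizer of $\langle\cdot,u_j\rangle$ among them. After a small perturbation of $u_j$, we have $s_j:=-\langle a_j,u_j\rangle\ne0$. Keep $n$ indices for which the $s_j$ have the same sign $\sigma$. Put
$$p_j=u_j/s_j\in\pi(U_j),\qquad h_i=\sigma(1+\langle a_i,\cdot\rangle).$$
Then $h_i(p_j)=\langle a_i-a_j,u_j\rangle/|s_j|>0$ for $i\ne j$. Apply Lemma 7 to the functions $h_i\circ\pi$ and to preimages of the $p_j$ in $U_j$. This proves the claim.

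For $k=d-1$, condition (P) is exactly general position of hyperplanes. So the claim and Theorem 1 give the upper bound in (a). The upper bound in (c) follows from Theorem 1 together with the claim if $\gamma=k$, and together with (5) otherwise. The upper bound in (d) follows from (5) and the planar Erdős–Szekeres bound.

### 5.3. The lower bounds in (a) and (c)

We use a doubling construction in the spirit of [13]. To a $(d-k)\times(k+1)$ matrix $M$ associate the $k$-flat
$$U_M=\Big\{(\xi,\eta)\in\mathbb R^k\times\mathbb R^{d-k}:\eta=M\tbinom1\xi\Big\}.$$
The affine functions vanishing on $U_M$ are those of the form $y^T\big(\eta-M\binom1\xi\big)$. Suppose that two or more flats $U_{M_z}$ are in convex position. Then Lemma 7, after normalization, gives unit vectors $x_z\in S^k$ and $y_z\in S^{d-k-1}$ with
$$y_z^T(M_{z'}-M_z)x_{z'}>0\qquad(z\ne z').\tag{6}$$

Let $\delta=1/(20L)$, and let $B_1,\dots,B_L$ be matrices of operator norm at most 1, to be chosen below. For $z\in\{0,1\}^L$ put $M_z=\sum_iz_i\varepsilon^iB_i$. If $\varepsilon>0$ is small enough, then
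$$\|\varepsilon^{-i}(M_{z'}-M_z)-B_i\|<\delta$$
whenever $z,z'$ first differ at $i$ and $z_i=0$.

Perturb the $M_z$ slightly so that these strict inequalities persist and the flats form a generic family. This is possible because (S), with $E=\{\xi=0\}$, and (P), with the map $(\xi,\eta)\mapsto(\xi,\eta_1)$, both hold outside a proper algebraic set of tuples of matrices.

Consider a subfamily in convex position with at least two members. For its members $z,z'$ that first differ at $i$, with $z_i=0$, (6) gives
$$y_z^TB_ix_{z'}>-\delta,\qquad y_{z'}^TB_ix_z<\delta.\tag{7}$$

Fix a set $\mathcal N\subset S^k\times S^{d-k-1}$ of size $O(L^{d-1})$ that is a product of $\delta$-nets of the two spheres. Assign each member $z$ to some $(x,y)\in\mathcal N$ with $\|x_z-x\|\le\delta$ and $\|y_z-y\|\le\delta$. If $z,z'$ are both assigned to $(x,y)$, then by (7) their first difference lies in
$$I(x,y)=\{i:|y^TB_ix|<3\delta\}.$$
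So the strings assigned to $(x,y)$ have distinct restrictions to $I(x,y)$. The subfamily therefore has at most $\sum_{(x,y)\in\mathcal N}2^{|I(x,y)|}$ members.

Choose the $B_i$ independently and uniformly from the unit sphere of the Frobenius norm. The matrix $yx^T$ is a unit vector in a space of dimension $(k+1)(d-k)\ge2$. Hence $\Pr[i\in I(x,y)]\le C/L$, and
$$\mathbb E\,2^{|I(x,y)|}\le(1+C/L)^L=O(1).$$
For some choice of the $B_i$ we thus obtain $2^L$ generic flats in which every subfamily in convex position has size $O(L^{d-1})$. This proves the lower bounds in (a) and (c).

### 5.4. Lines in $\mathbb R^3$

Use the same construction with $k=1$ and $d=3$, but let $B_i$ be the rotation of $\mathbb R^2$ through the angle $i/L$. For a subfamily in convex position, let $\alpha_z$ and $\beta_z$ be the arguments of $x_z$ and $y_z$. Then (7) becomes
$$\cos(i/L+\alpha_{z'}-\beta_z)>-\delta,\qquad\cos(i/L+\alpha_z-\beta_{z'})<\delta.\tag{8}$$
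Divide the subfamily into $O(L)$ classes so that, in each class, $\alpha_z+\beta_z$ is within $\delta$ of a fixed angle $\omega$ modulo $2\pi$. We show that each class has at most four members.

Write $i(z,z')$ for the first coordinate at which $z$ and $z'$ differ. For $z,z'$ in one class, both angles in (8) are within $\delta$, modulo $2\pi$, of
$$\phi(z,z')=i(z,z')/L+\alpha_z+\alpha_{z'}-\omega.$$
Thus $|\cos\phi(z,z')|<2\delta$, so $\phi(z,z')$ is within $\pi\delta$ of $\pi/2+\pi\mathbb Z$.

Suppose that a class contains five strings. At the first coordinate where they do not all agree, three of them, $z^1,z^2,z^3$, take one value and another, $z^4$, takes the other. So $i(z^2,z^4)=i(z^3,z^4)$. Three binary strings cannot pairwise differ at the same coordinate, so we may label them with $i(z^1,z^2)\ne i(z^1,z^3)$. Now
$$\phi(z^1,z^2)+\phi(z^3,z^4)-\phi(z^1,z^3)-\phi(z^2,z^4)=\frac{i(z^1,z^2)-i(z^1,z^3)}L.$$
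The left side is within $4\pi\delta<1/L$ of $\pi\mathbb Z$. The right side has absolute value between $1/L$ and $1$. This is a contradiction.

Hence among these $2^L$ generic lines, every subfamily in convex position has size $O(L)$. This proves (d) and completes the proof of Theorem 2. ∎
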